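\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Xb}{\mathbb{X}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\gL}{\mathfrak{g}}
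\newcommand{\sL}{\mathfrak{s}}
\newcommand{\nL}{\mathfrak{n}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title[Convex domains with non-compact automorphism group]{The automorphism group and limit set of a convex domain with $C^1$ or $C^2$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a bounded convex domain with $C^2$ boundary has non-compact automorphism group, then this group is a compact extension of the automorphism group of a ball $\Bb_k$, one of its orbits is a holomorphically embedded copy of $\Bb_k$, and its limit set is a sphere of dimension $2k-1$. Combined with work of Zimmer, this proves the Greene--Krantz conjecture for convex domains. The statement is false for $C^{1,1}$ boundaries. It holds for $C^1$ boundaries if the limit set meets two closed complex faces.
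\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Cb^d$ be a bounded domain. Its group of biholomorphisms $\Aut(\Omega)$ is a Lie group acting properly on $\Omega$. The \emph{limit set} $\Lc(\Omega)$ consists of the boundary points at which some orbit accumulates. If $\Omega$ is convex with $C^1$ boundary, a \emph{closed complex face}, or just a \emph{face}, is the intersection of $\partial\Omega$ with one of its complex tangent hyperplanes.

The basic examples are the domains
\begin{align*}
\{(z,w)\in\Cb^k\times\Cb^{d-k}:\norm{z}^2+\norm{w}^p<1\},\qquad p>2.
\end{align*}
Their automorphism groups are compact extensions of $\Aut(\Bb_k)$, where $\Bb_k$ is the unit ball of $\Cb^k$, and their limit set is $\partial\Bb_k\times\{0\}$.

Zimmer~\cite{ZII} studied convex domains with $C^{1,\epsilon}$ boundary whose limit set meets two faces. He showed that $\Aut(\Omega)$ has finitely many components, that up to a compact factor it is a simple group of real rank one, and that $\Lc(\Omega)$ is a sphere. He left open whether $\mathrm{SO}(k,1)$, $\mathrm{Sp}(k,1)$ or $F_4^{-20}$ can occur. We show that only $\mathrm{SU}(k,1)$ occurs, that $C^1$ regularity is enough, and that for $C^2$ boundaries the hypothesis about two faces is unnecessary.

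\begin{theorem}\label{thm:main}
Suppose $\Omega\subset\Cb^d$ is a bounded convex domain and either
\begin{enumerate}
\item[(a)] $\partial\Omega$ is $C^2$ and $\Aut(\Omega)$ is non-compact, or
\item[(b)] $\partial\Omega$ is $C^1$ and $\Lc(\Omega)$ meets at least two faces.
\end{enumerate}
Then for some $1\leq k\leq d$ the following hold.
\begin{enumerate}
\item There is a continuous surjective homomorphism $\rho:\Aut(\Omega)\to\Aut(\Bb_k)$ with compact kernel. The group $\Aut(\Omega)$ has finitely many components, and its Lie algebra is the direct sum of $\su(k,1)$ and a compact Lie algebra.
\item There is a $\rho$-equivariant holomorphic embedding $\iota:\Bb_k\to\Omega$ which preserves Kobayashi distances.
\item The map $\iota$ has a H\"older continuous extension to $\overline{\Bb}_k$, which maps $\partial\Bb_k$ homeomorphically onto $\Lc(\Omega)$.
\end{enumerate}
In particular, $\Lc(\Omega)$ has codimension $2(d-k)$ in $\partial\Omega$, and if $k=d$ then $\Omega$ is biholomorphic to the ball.
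\end{theorem}

In case (a) the proof shows that $\Lc(\Omega)$ meets two faces. A smoothly bounded convex domain with this property has finite type and is biholomorphic to a \emph{polynomial ellipsoid}, that is, a domain $\{\abs{z_1}^2+P(z_2,\dots,z_d)<1\}$ with $P$ a weighted homogeneous balanced polynomial~\cite[Theorems 1.4, 8.1, 9.1 and Proposition 10.1]{Z17}. So we obtain the following.

\begin{corollary}\label{cor:GK}
A bounded convex domain with $C^\infty$ boundary and non-compact automorphism group has finite type and is biholomorphic to a polynomial ellipsoid.
\end{corollary}

The bidisc shows that the $C^1$ hypothesis in (b) cannot be dropped. The regularity in (a) is also sharp.

\begin{proposition}\label{prop:example}
For each $d\geq2$ there is a bounded strictly convex domain in $\Cb^d$ with $C^{1,1}$ boundary whose limit set is a single point.
\end{proposition}

\begin{remark}
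Theorem 1.1 of~\cite{ZII} also asserts that the simple factor is closed and has finite center. This holds only modulo a compact normal subgroup. Indeed, the domain $\{\abs{z}^2+\abs{w}^p<1\}\subset\Cb^2$ has the automorphisms $(\phi(z),\phi'(z)^{1/p}w)$ with $\phi\in\Aut(\Db)$. So the center of the simple factor contains the maps $(z,e^{2\pi ij/p}w)$ for all integers $j$, and it is infinite when $p>2$ is irrational.
\end{remark}

\subsection{Prior work and motivation}

Wong~\cite{W} and Rosay~\cite{R} proved that a bounded domain whose limit set contains a $C^2$ strongly pseudoconvex point is biholomorphic to the ball. Bedford and Pinchuk~\cite{BP} proved Corollary~\ref{cor:GK} assuming finite type. For finite type domains with two limit points, conclusions like those of Theorem~\ref{thm:main} are due to Zimmer~\cite{ZI}.

Greene and Krantz~\cite{GK} conjectured that every point of the limit set of a smoothly bounded pseudoconvex domain has finite type. Corollary~\ref{cor:GK} contains the convex case. That case is also stated in a preprint of Krantz~\cite{Kr}, with an argument based on the $\bar\partial$-equation which we do not use. The later paper~\cite{Z17} treats it as open, and proves it when the limit set meets two faces.

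Theorem~\ref{thm:GP} below was proved in~\cite{Z17} for $C^{1,\epsilon}$ boundaries. Closely related visibility theorems for strictly convex and $\Cb$-strictly convex domains appear in~\cite{NS,Vis}; the second of these also works with Lempert's left inverses. We use the rescaling method of Frankel~\cite{F89,F91}, and the idea of rescaling again along a parabolic flow comes from~\cite{BP}. Lemma~\ref{lem:two} follows ideas of Karlsson~\cite{Ka}. The link between invariant cones and Hermitian Lie algebras is due to Kostant and Vinberg, see~\cite{V}.

\subsection{Structure of the paper}

Sections~\ref{sec:kob} and~\ref{sec:flows} develop tools for $C^1$ domains, and Section~\ref{sec:C1} proves case (b). Section~\ref{sec:est} contains estimates for $C^2$ domains, and Section~\ref{sec:C2} reduces case (a) to case (b). Proposition~\ref{prop:example} is proved in Section~\ref{sec:example}.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

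Rescaling along a divergent sequence of automorphisms identifies $\Omega$ with a domain $\{\Imag\zeta>F(w)\}$. Translation in $\zeta$ gives a flow which is defined for all times in the upper half-plane. In case (b) there are such flows attached to two different faces, and this forces $\Aut(\Omega)$ to be reductive of rank one. Their generators lie in an invariant convex cone, which singles out $\su(k,1)$.

In case (a), suppose the limit set lies in one face. We first show that there is only one such flow. We then take an orbit point at distance $\delta$ from the boundary and slide it, parallel to the boundary, by a large multiple of $\sqrt\delta$. Since the boundary is $C^2$, this does not change the rescaled limit, provided $F$ is finite everywhere. So the point stays near the orbit. This contradicts a distance estimate supplied by the flow. The finiteness of $F$ comes from a contraction principle proved in Section~\ref{sec:est}.

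\subsection{Some notation}

From now on, $\Omega$ is a bounded convex domain with $C^1$ boundary and $0\in\Omega$. We write $G=\Aut(\Omega)$ and $G_0$ for its identity component. Its Lie algebra $\gL$ is the space of complete holomorphic vector fields on $\Omega$. By Liouville's theorem, $\gL\cap i\gL=0$.

The unit disc, unit circle and upper half-plane are $\Db$, $\Tb$ and $\Hb$. Integrals over $\Tb$ use the uniform probability measure. The Kobayashi distance and metric are $K_\Omega$ and $k_\Omega$, normalized so that $K_{\Hb}(i,is)=\frac12\abs{\log s}$. The Gromov product is
\begin{align*}
(z|w)=\tfrac12\big(K_\Omega(0,z)+K_\Omega(0,w)-K_\Omega(z,w)\big).
\end{align*}
The letters $c,C$ denote positive constants which may change from line to line.

To avoid repeatedly passing to subsequences, we take limits of sequences along a fixed non-principal ultrafilter. In particular, every sequence in a compact space converges.

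\section{The Kobayashi metric and complex geodesics}\label{sec:kob}

We use standard facts about the Kobayashi metric from~\cite{A,JP}. In particular, $K_\Omega$ is a proper distance.

\subsection{Supporting functions}

Let $\mu$ be the Minkowski functional of $\Omega$ and let $\delta=1-\mu$. The function $\delta$ is concave, and on $\Omega$ it is comparable to the distance to $\partial\Omega$. For $z\neq0$ let $a_z$ be the complex linear functional with $\Real a_z=d\mu_z$, and set
\begin{align*}
\ell_z(w)=i\big(\delta(z)-a_z(w-z)\big).
\end{align*}
Then $\ell_z(z)=i\delta(z)$ and $\Imag\ell_z=1-\Real a_z\geq\delta$. So $\ell_z$ maps $\Omega$ into $\Hb$. By the Schwarz lemma, every holomorphic $\phi:\Omega\to\Hb$ satisfies
\begin{equation}\label{eq:schwarz}
\abs{\phi(w)-\Real\phi(z)}\leq\Imag\phi(z)\,e^{2K_\Omega(z,w)}.
\end{equation}
In particular,
\begin{equation}\label{eq:ell}
\delta(w)\leq\abs{\ell_z(w)}\leq\delta(z)\,e^{2K_\Omega(z,w)}.
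\end{equation}

The face of $x\in\partial\Omega$ is $\Fc=\overline\Omega\cap\{\ell_x=0\}$. Since $\partial\Omega$ is $C^1$, the function $\ell_x=:\ell_{\Fc}$ depends only on $\Fc$, and distinct faces are disjoint. We write $z_n\to\Fc$ if the Euclidean distance from $z_n$ to $\Fc$ tends to zero. In that case $\ell_{z_n}\to\ell_{\Fc}$. So by~\eqref{eq:ell}, sequences at bounded Kobayashi distance tend to the same face. In particular, if $\psi_n:\Db\to\Omega$ are holomorphic and $\psi_n(0)\to\Fc$, then $\lim\psi_n$ takes values in $\Fc$.

\subsection{Dual maps}

A \emph{complex geodesic} is a holomorphic isometric embedding $\gamma:\Db\to\Omega$. The following is due to Lempert and Royden--Wong.

\begin{theorem}[{\cite{L,RWK}, \cite[Section 8.2]{JP}}]
Any two points of $\Omega$ lie on a complex geodesic. Every complex geodesic $\gamma$ has a dual map $\wt\gamma\in H^1(\Db,(\Cb^d)^*)$ such that, for almost every $\xi\in\Tb$,
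\begin{align*}
\gamma(\xi)\in\partial\Omega\quad\text{and}\quad\wt\gamma(\xi)=\xi\,p(\xi)\,a_{\gamma(\xi)}\text{ with }p(\xi)>0.
\end{align*}
\end{theorem}

For $w\in\Cb^d$ let $Q_w(\zeta)=\langle\gamma(\zeta)-w,\wt\gamma(\zeta)\rangle$. On $\Tb$ we have
\begin{equation}\label{eq:ReQ}
\Real\big(Q_w(\xi)/\xi\big)=p(\xi)\Imag\ell_{\gamma(\xi)}(w).
\end{equation}
We recall the construction of the left inverse. For $w\in\Omega$ and $\epsilon>0$, the function $Q_w(\zeta)/\zeta+\epsilon$ has positive real part near $\Tb$. So $Q_w(\zeta)+\epsilon\zeta$ has exactly one zero. This zero depends holomorphically on $w$ and equals $0$ when $w=\gamma(0)$. Letting $\epsilon\to0$ gives a holomorphic map $\pi:\Omega\to\Db$ with $Q_w(\pi(w))=0$. By~\eqref{eq:ReQ},
\begin{equation}\label{eq:factor}
Q_w(\zeta)=(\zeta-\pi(w))(1-\overline{\pi(w)}\zeta)P_w(\zeta),\qquad\Real P_w>0\text{ on }\Db.
\end{equation}
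Hence $\pi(w)$ is the only zero of $Q_w$, and $\pi\circ\gamma=\mathrm{id}$.

Let $b=\langle\gamma'(0),\wt\gamma(0)\rangle$. Integrating~\eqref{eq:ReQ} with $w=\gamma(\lambda\xi)$ gives
\begin{equation}\label{eq:b}
\int_{\Tb}p(\xi)\Imag\ell_{\gamma(\xi)}(\gamma(\lambda\xi))=\Real\big((1-\lambda)b\big)\qquad(\lambda\in\Db).
\end{equation}
The left side is always positive, so $b>0$. For $m\in\Aut(\Db)$, the geodesic $\gamma\circ m$ has the dual map $(\wt\gamma\circ m)/m'$. So $\langle\gamma',\wt\gamma\rangle$ is real everywhere, and hence identically $b$.

We call $\gamma$ \emph{centered} if $\pi(0)=0$ and $\int_{\Tb}p=1$. This can be arranged by reparametrizing $\gamma$ and scaling $\wt\gamma$. For centered $\gamma$, let $f=P_0$ and define the affine functions
\begin{align*}
L_\zeta(w)=Q_w(\zeta)/f(\zeta)=\zeta-\langle w,\wt\gamma(\zeta)/f(\zeta)\rangle.
\end{align*}
On $\Tb$ we have $f=p\,a_\gamma(\gamma)$, where $a_\gamma(\gamma)$ is bounded and has real part $1$. So $\Real f(0)=1$ and $\abs{\arg f}\leq\pi/2-c$. Hence $f$ is outer, and $\abs{f(\zeta)}\geq c(1-\abs\zeta)^{\theta}$ for some $\theta\in(0,1)$. Also $\norm{\wt\gamma/f}\leq C$ on $\Tb$, and therefore on $\Db$. These constants depend only on $\Omega$.

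\begin{lemma}\label{lem:L}
Suppose $\gamma$ is centered, $\xi\in\Tb$, $w\in\Omega$ and $\abs{\pi(w)-\xi}\leq r\leq1/2$. Then $\abs{L_{(1-r)\xi}(w)}\leq Cr^{1-\theta}$.
\end{lemma}

\begin{proof}
We have $\abs{P_w(0)}\leq2\abs{Q_w(0)}\leq C$, and so $\abs{P_w((1-r)\xi)}\leq C/r$. By~\eqref{eq:factor}, $\abs{Q_w((1-r)\xi)}\leq Cr$. Now divide by $f$.
\end{proof}

\subsection{The Gromov product}

\begin{lemma}\label{lem:escape}
If $\gamma_n$ are centered geodesics and $\gamma_n(0)\to\Fc$, then $\gamma_n\to\Fc$ uniformly on $\Db$ and $b_n\to0$.
\end{lemma}

\begin{proof}
Let $\ell=\ell_{\Fc}$. The functions $\ell\circ\gamma_n$ are uniformly bounded, have positive imaginary part, and tend to $0$ at the origin. So they tend to $0$ in $L^2(\Tb)$, and $\gamma_n\to\Fc$ in measure on $\Tb$. Hence $\wt\gamma_n/f_n\to\xi\,a_x/a_x(x)$ boundedly in measure, where $x\in\Fc$. It follows that $b_n\to0$ and that $L^n_\zeta\to\zeta\ell/\ell(0)$ for each $\zeta\in\Db$.

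Suppose $\gamma_n(\zeta_n)\to y$ and $\zeta_n\to\xi$. If $\abs\xi<1$, then $y\in\Fc$. If $\abs\xi=1$, then Lemma~\ref{lem:L} gives $\abs{\ell(y)}\leq Cr^{1-\theta}$ for every small $r$, and again $y\in\Fc$.
\end{proof}

\begin{theorem}\label{thm:GP}
If $z_n,w_n\in\Omega$ and $(z_n|w_n)\to\infty$, then $z_n$ and $w_n$ tend to the same face.
\end{theorem}

\begin{proof}
Let $z_n\to x$ and $w_n\to y$, and let $\gamma_n$ be a centered geodesic through $z_n$ and $w_n$. By Lemma~\ref{lem:escape} we may assume that $\gamma_n(0)$ converges in $\Omega$. Then the Gromov product of $\pi_n(z_n)$ and $\pi_n(w_n)$ in $\Db$ tends to infinity. So both points lie within $r_n\to0$ of some $\xi\in\Tb$.

Let $L=\lim L^n_{(1-r_n)\xi}$. Then $L(0)=\xi$, and $L(x)=L(y)=0$ by Lemma~\ref{lem:L}. Any zero $w\in\Omega$ of $L^n_\zeta$ has $\pi_n(w)=\zeta$, and hence $K_\Omega(0,w)\geq K_{\Db}(0,\zeta)$. So $L$ has no zeros in $\Omega$ by Hurwitz's theorem. Thus $\{L=0\}$ is the complex tangent hyperplane at both $x$ and $y$.
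\end{proof}

\section{Constructing flows by rescaling}\label{sec:flows}

Let $\Xb_d$ be the space of convex domains in $\Cb^d$ containing no complex line, with the local Hausdorff topology.

\begin{theorem}[{Frankel \cite{F89,F91}, see also \cite[Section 5]{ZII}}]\label{thm:frankel}\
\begin{enumerate}
\item For any $z_n\in\Omega$ there are invertible complex affine maps $A_n$ such that $A_nz_n=0$ and $A_n\Omega$ converges to a domain in $\Xb_d$ containing $0$.
\item Suppose $\Omega_n\to\wh\Omega$ in $\Xb_d$. Then $K_{\Omega_n}\to K_{\wh\Omega}$ locally uniformly. If $y_n$ converges in $\wh\Omega$, so does every sequence at bounded $K_{\Omega_n}$-distance from $y_n$. If moreover $\Phi_n:\Omega\to\Omega_n$ are biholomorphisms and $\Phi_n^{-1}(y_n)$ converges in $\Omega$, then $\Phi_n$ converges to a biholomorphism $\Omega\to\wh\Omega$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:rescale}
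Suppose $g_n\in G$ and $z_n=g_n0\to\Fc$. Let $\delta_n=\delta(z_n)$, choose a vector $\nu$ with $d\ell_{\Fc}(\nu)=1$, and let $\nu_n=\nu/d\ell_{z_n}(\nu)$. Then there are affine maps $A_n$ of the form
\begin{align*}
A_n^{-1}(\zeta,w)=z_n+(\zeta-i)\delta_n\nu_n+B_nw,\qquad B_n:\Cb^{d-1}\to\ker a_{z_n}\text{ linear},
\end{align*}
such that $A_ng_n$ converges to a biholomorphism $\Phi$ from $\Omega$ onto
\begin{align*}
\wh\Omega=\lim A_n\Omega=\{(\zeta,w)\in\Cb\times D:\Imag\zeta>F(w)\}.
\end{align*}
Here $D\subset\Cb^{d-1}$ is a convex domain and $F:D\to[0,\infty)$ is convex with $F(0)=0$. Moreover,
\begin{align*}
X:=\Phi^*\partial_\zeta=\lim\delta_n\,g_n^*\nu\quad\text{and}\quad h_X:=(\Imag\zeta-F)\circ\Phi=\lim\delta\circ g_n/\delta_n,
\end{align*}
and $X$ does not depend on $\nu$.
\end{proposition}

\begin{proof}
Start with $A_n$ and $\wh\Omega$ from Theorem~\ref{thm:frankel}. The concave functions $\delta\circ A_n^{-1}/\delta_n$ are positive on $A_n\Omega$ and equal $1$ at $0$. So they converge locally uniformly on $\wh\Omega$ to a positive concave function $\wh\delta$. Likewise $\ell_{z_n}\circ A_n^{-1}/\delta_n$ converges to an affine function $\lambda$ with $\Imag\lambda\geq\wh\delta$. The linear maps $\delta_n\,dA_n$ converge to a linear map $T$, because $\Omega$ contains a ball of radius $c\delta_n$ about $z_n$ and $\wh\Omega$ contains no complex line.

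If $y\in\wh\Omega$, then $A_n^{-1}y\to\Fc$. As $\delta$ is $C^1$ near $\Fc$,
\begin{align*}
\delta(A_n^{-1}y+\delta_nv)/\delta_n\to\wh\delta(y)+\Imag d\ell_{\Fc}(v)
\end{align*}
locally uniformly in $v\in\Cb^d$. So $y+Tv\in\wh\Omega$ exactly when the right side is positive, and then the right side equals $\wh\delta(y+Tv)$. Since $\wh\Omega$ contains no complex line, $T$ vanishes on $\ker d\ell_{\Fc}$. Hence $T\nu$ is independent of $\nu$. Also $d\lambda(T\nu)=1$.

Composing the $A_n$ with a convergent sequence in the affine group, we can now put them in the stated form. Then $\lambda=\zeta$, $T\nu=\partial_\zeta$, and $F=\Imag\zeta-\wh\delta$ depends only on $w$.
\end{proof}

Let $\Xc\subset\gL$ be the set of all fields $X$ obtained in this way. We call $h_X$ the \emph{height}, and note that $h_X(0)=1$. The complex flow $u_\zeta=u^X_\zeta$ of $X$ is defined at $z$ when $\Imag\zeta>-h_X(z)$, and $h_X(u_\zeta z)=h_X(z)+\Imag\zeta$. Its orbits will be called \emph{leaves}.

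\begin{proposition}\label{prop:flow} Let $X\in\Xc$.
\begin{enumerate}
\item Each leaf is a complex geodesic, $k_\Omega(z;X(z))=1/(2h_X(z))$, and $\abs{\log h_X(z)}\leq2K_\Omega(0,z)$.
\item $K_\Omega(u_\zeta z,u_{\zeta'}z')\leq\max\{K_{\Hb}(\zeta,\zeta'),K_\Omega(z,z')\}$ for $\zeta,\zeta'\in\Hb$.
\item $k_\Omega(z;v)\leq2\big(1+\Imag\zeta/h_X(z)\big)\,k_\Omega(u_\zeta z;du_\zeta(v))$ for $\Imag\zeta\geq0$.
\item The set $\Xc$ is compact. For $g\in G$ it contains $h_X(g0)\,g^*X$, whose height is $h_X\circ g/h_X(g0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A supporting affine function of $F$ at $w_0$ can be written as $\Imag q$ with $q$ complex affine. Then $\zeta-q(w)$ maps $\wh\Omega$ into $\Hb$, and maps the leaf over $w_0$ bijectively onto $\Hb$. Together with~\eqref{eq:ell}, this gives (1).

Part (2) holds because $(\zeta,z)\mapsto u_\zeta z$ is a holomorphic map $\Hb\times\Omega\to\Omega$.

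For (3), let $r(y)$ be the largest $r$ with $y+r\Db v\subset\wh\Omega$. Since $\wh\Omega$ is convex, $r$ is concave and $1/(2r(y))\leq k_{\wh\Omega}(y;v)\leq1/r(y)$. Now use the concavity of $r$ along a leaf.

Finally, $\Xc$ is the cluster set, as $g\to\infty$, of the normal family $\delta(z)\,g^*(iz/a_z(z))$, where $z=g0$. So it is compact. Replacing $g_n$ by $g_ng$ gives the rest of (4).
\end{proof}

Let $\Cc$ be the set of $X\in\gL$ such that the flow of $iX$ exists for all positive time. It is $\Ad(G)$-invariant and contains $\Xc$.

\begin{lemma}\label{lem:cone}
The set $\Cc$ is a closed convex cone and $\Cc\cap-\Cc=0$.
\end{lemma}

\begin{proof}
If a holomorphic field $V$ has a forward flow $\phi_t$, then each $\phi_t$ is $1$-Lipschitz and $K_\Omega(z,\phi_tz)\leq t\,k_\Omega(z;V(z))$. Since $K_\Omega$ is proper, such fields are closed under limits. By the Lie product formula they are also closed under sums. The last assertion follows from $\gL\cap i\gL=0$.
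\end{proof}

\section{Proof of Theorem~\ref{thm:main} in the $C^1$ case}\label{sec:C1}

In this section we assume that $\Lc(\Omega)$ meets two faces.

\subsection{The action at infinity}

If $z_n\in\Omega$ tends to $\partial\Omega$, its \emph{end} $[z_n]$ is the map which assigns to each $g\in G$ the face to which $gz_n$ tends. The group $G$ acts on ends by $g[z_n]=[gz_n]$. By Theorem~\ref{thm:GP}, $[z_n]=[w_n]$ if $(z_n|w_n)\to\infty$, and in particular if $K_\Omega(z_n,w_n)$ is bounded. The same holds if $\lim_m\lim_n(z_n|w_m)=\infty$, by a diagonal argument for each fixed $g$.

\begin{lemma}\label{lem:two}
If $g_m\to\infty$ in $G$ and every $g_m$ fixes $[z_n]$, then $[z_n]$ equals $[g_m0]$ or $[g_m^{-1}0]$.
\end{lemma}

\begin{proof}
We have $(g_mz_n|g_m0)+(z_n|g_m^{-1}0)=K_\Omega(0,g_m0)$. So $\lim_m\lim_n$ of one of the two terms is infinite. Since $[g_mz_n]=[z_n]$ for each $m$, the diagonal argument applies in either case.
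\end{proof}

\begin{lemma}\label{lem:nofix}
A subgroup of $G$ which is normalized by $G_0$ and fixes an end is relatively compact.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:two} the subgroup fixes at most two ends. These are permuted by $G_0$, so $G_0$ fixes an end $[y_n]$.

Let $\Fc$ be any face meeting $\Lc(\Omega)$, and choose $g_n$ with $g_n^{-1}0\to\Fc$. Let $z_n=g_n0\to x$, and apply Proposition~\ref{prop:rescale} with $\nu=ix/a_x(x)$. Put $\zeta_m=im\,a_x(x)\in\Hb$. Then $\zeta_m\nu=-mx$, and so $g_n^{-1}((1-m\delta_n)z_n)\to u_{\zeta_m}0$. By convexity, $K_\Omega(0,(1-m\delta_n)z_n)\leq K_\Omega(0,z_n)$. Therefore
\begin{equation}\label{eq:direction}
\lim_n\,(g_n^{-1}0\,|\,u_{\zeta_m}0)\geq\tfrac12K_\Omega(0,u_{\zeta_m}0),
\end{equation}
and so $u_{\zeta_m}0\to\Fc$. Since the leaf through $0$ is a complex geodesic, $(u_{\pm m}0|u_{\zeta_m}0)\to\infty$. Hence $u_{\pm m}0\to\Fc$, and Lemma~\ref{lem:two} gives $y_n\to\Fc$. This cannot hold for two different faces.
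\end{proof}

\subsection{The non-compact factor is $\su(k,1)$}

\begin{lemma}\label{lem:lie}
There is a decomposition into ideals $\gL=\sL\oplus\nL$ such that $\sL\cong\su(k,1)$ and the centralizer of $\sL$ in $G$ is compact. The center of a maximal compact subalgebra of $\sL$ is spanned by some $Z\in\Cc$.
\end{lemma}

\begin{proof}
Suppose the solvable radical of $G_0$ is non-compact, and let $H$ be the last non-compact term of its closed derived series. Take $g_n\to\infty$ in $H$. For $g\in H$ the sequence $g_n^{-1}gg_n$ is relatively compact, so $g$ fixes $[g_n0]$. This contradicts Lemma~\ref{lem:nofix}. So the radical is compact and $\gL$ is reductive.

By Proposition~\ref{prop:rescale}, $G_0$ is non-compact. So $\gL$ has a non-compact simple ideal $\sL$. Let $\nL$ be the complementary ideal, and let $S$ be the connected subgroup with Lie algebra $\sL$. The centralizer of $S$ fixes $[g_n0]$ for any $g_n\in S$ which diverges in $G$. So it is compact by Lemma~\ref{lem:nofix}. It follows that $\sL$ is $G$-invariant and that $G\to\Aut(\sL)$ is proper.

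Let $\mathfrak a\subset\sL$ be a maximal split abelian subalgebra. The abelian group $\exp\mathfrak a$ fixes an end $\mathbf e$. For every non-zero $V\in\mathfrak a$, Lemma~\ref{lem:two} gives $\mathbf e=[\exp(\pm nV)0]$ for some choice of sign. So the centralizer of $V$ fixes $\mathbf e$. If $\dim\mathfrak a\geq2$, then every restricted root vanishes on some $V\neq0$, and these centralizers generate $S$. This contradicts Lemma~\ref{lem:nofix}. So $\sL$ has real rank one.

If $X\in\Xc$, then $X\notin\nL$. So $\Ad(S)X$ is unbounded, while its $\nL$-component is constant. Hence $\Cc\cap\sL$ contains a non-zero element. By Lemma~\ref{lem:cone}, its average $Z$ over a maximal compact subgroup of $\Ad(S)$ is a non-zero element of $\Cc$. Since $Z$ is fixed by that subgroup, $\sL$ is of Hermitian type. The Hermitian simple Lie algebras of real rank one are the $\su(k,1)$.
\end{proof}

\subsection{An orbit is a ball}

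Suppose $Z'\in\Cc$ vanishes at $q$. The flow of $Z'$ is relatively compact, and the flow of $iZ'$ consists of self-maps fixing $q$. So $dZ'(q)=i\Theta$, where $\Theta$ is diagonalizable with non-negative eigenvalues.

\begin{lemma}\label{lem:holo}
Let $\sL'\subset\gL$ be a subalgebra isomorphic to $\su(j,1)$, with Cartan decomposition $\mathfrak k'\oplus\mathfrak p'$. Suppose that the center of $\mathfrak k'$ is spanned by $Z'\in\Cc$, and that $\mathfrak k'$ vanishes at $q$. Then the orbit map of $q$ induces a holomorphic map $\Bb_j\to\Omega$.
\end{lemma}

\begin{proof}
Scale $Z'$ so that its flow acts on $\mathfrak p'$ by $e^{tJ}$ with $J^2=-1$. Then $J$ defines an invariant complex structure which identifies the symmetric space with $\Bb_j$. Evaluation at $q$ intertwines $J$ with $i\Theta$. So its image lies in $\ker(\Theta^2-1)=\ker(\Theta-1)$, and evaluation is complex linear. The lemma follows by equivariance.
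\end{proof}

The stabilizer $U$ of $Z$ in $G$ is compact. For $g\in G$, the element $\Ad(g)Z$ is $S$-conjugate to $\pm Z$, and the sign is positive by Lemma~\ref{lem:cone}. So $G=SU$. A compact group of automorphisms of a bounded convex domain has a fixed point~\cite[Theorem 12.2]{F89}. We choose the origin to be fixed by $U$, and define $\Xc$ using this origin.

By Lemma~\ref{lem:holo} and properness, the orbit map gives a closed holomorphic embedding $\iota:\Bb_k\to\Omega$ with image $G\cdot0=S\cdot0$. The action of $G$ on this orbit defines $\rho$. Its kernel is a closed subgroup of $U$ with Lie algebra $\nL$, and $\rho(S)=\Aut(\Bb_k)$. This proves part (1) of Theorem~\ref{thm:main}.

Given $\xi\in\partial\Bb_k$, identify $\Bb_k$ with $\{\Imag\zeta>\norm w^2\}$ so that $\xi$ and $0$ become $\infty$ and $(i,0)$. Let $Y_\xi\in\sL$ be the field acting there as $\partial_\zeta$. Let $\tau_t\in S$ be the one-parameter group acting as $(\zeta,w)\mapsto(e^{-2t}\zeta,e^{-t}w)$. The next lemma completes part (2).

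\begin{lemma}\label{lem:identify}
The map $\iota$ is an isometric embedding. The field $X$ which Proposition~\ref{prop:rescale} associates to a sequence $g_n$ is $Y_\xi$, where $\xi=\lim\rho(g_n)^{-1}0$.
\end{lemma}

\begin{proof}
Since $X$ is tangent to $\iota(\Bb_k)$, this ball is a union of leaves. They are complex geodesics of $\Omega$, and hence of $\Bb_k$. As $\Aut(\Bb_k)$ is transitive on complex geodesics, $\iota$ is isometric.

The rays $s\mapsto u_{is}z$ in $\Bb_k$ stay at bounded distance from each other. So they have a common endpoint, which is $\xi$ by~\eqref{eq:direction}. Thus the leaves in the ball are the sets where $w$ is constant, and $X$ acts as $\kappa(w)\partial_\zeta$ with $\kappa$ positive and holomorphic. So $\kappa$ is constant, and $\kappa=1$ because $h_X(0)=1$. Hence $X=Y_\xi+X'$ with $X'\in\nL$.

By Proposition~\ref{prop:flow}(4), $Y_\xi=\lim_{t\to\infty}e^{-2t}\tau_t^*X$ belongs to $\Xc$. The identity $du^X_\zeta(0)=du^{Y_\xi}_\zeta(0)\,e^{\zeta\,dX'(0)}$ holds for real $\zeta$, and hence on $\Hb$. By Proposition~\ref{prop:flow}(3), the matrices $e^{\pm is\,dX'(0)}$ grow at most linearly in $s$. But $dX'(0)$ is diagonalizable with imaginary eigenvalues. So $dX'(0)=0$, and $X'=0$ by Cartan's uniqueness theorem.
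\end{proof}

\subsection{The limit set is the boundary of this ball}

Fix $\xi\in\partial\Bb_k$ and let $u_\zeta$ be the flow of $Y_\xi$. The maps $T_t=u_{i(1-e^{-2t})}\circ\tau_t$, $t\geq0$, form a semigroup of self-maps of $\Omega$ fixing $0$.

\begin{lemma}\label{lem:contract}
$dT_t(0)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The fields $Y_\xi$ and $Y_{-\xi}$ generate a subalgebra $\sL'\cong\su(1,1)$, and they act on the leaf through $0$ as $\partial_\zeta$ and $\zeta^2\partial_\zeta$. Let $Z'=Y_\xi+Y_{-\xi}\in\Cc$, and let $P\in\sL'\oplus i\sL'$ be the field acting as $(\zeta-i)^2\partial_\zeta$. Both vanish at $0$, and $[Z',P]$ is a non-zero multiple of $P$. The generator of $T_t$ is $i(Z'-P)$. So its derivative at $0$ has the same eigenvalues as $i\,dZ'(0)=-\Theta$. It remains to show that $\ker\Theta=0$.

Suppose not. By Cartan's linearization theorem, the zero set of $Z'$ has positive dimension. So it contains a sequence $q_n\to\partial\Omega$. By Lemma~\ref{lem:holo}, each element of $\exp\sL'$ moves the $q_n$ a bounded distance, and so fixes $[q_n]$. By Lemma~\ref{lem:two}, $[q_n]=[\tau_{\pm n}0]$ for some choice of sign. This end is fixed by the stabilizer of $\mp\xi$ in $S$. The Lie algebra of that stabilizer is maximal in $\sL$ and does not contain $\sL'$. So $S$ fixes $[q_n]$, contradicting Lemma~\ref{lem:nofix}.
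\end{proof}

\begin{proof}[Proof of part (3) of Theorem~\ref{thm:main}]
Fix $s$ with $\norm{dT_s(0)}<1/2$. Suppose $g_n\in U\tau_{t_n}$ and $t_n\to\infty$. By Lemma~\ref{lem:identify}, the map $\Phi=\lim A_ng_n$ conjugates $u_\zeta$ to a translation. Since the $A_n$ are affine,
\begin{align*}
dg_n(0)^{-1}\,d(g_n\tau_s)(0)\to d\Phi(0)^{-1}\,d(\Phi\tau_s)(0)=dT_s(0).
\end{align*}
So $\norm{d(g\tau_s)(0)}\leq\frac12\norm{dg(0)}$ whenever $g\in U\tau_t$ and $t$ is large. As $G=\bigcup_{t\geq0}U\tau_tU$, we get
\begin{align*}
\norm{dg(0)}\leq Ce^{-cK_\Omega(0,g0)}\qquad(g\in G).
\end{align*}
By equivariance, $\norm{d\iota(z)}\leq C(1-\norm z)^{c-1}$. Hence $\iota$ has a H\"older extension to $\overline{\Bb}_k$.

If $g_n\to\infty$, then $\lim g_n$ is the composition of $\Phi$ with the affine map $\lim A_n^{-1}$. Its derivative at $0$ vanishes, so it is constant. Therefore $\Lc(\Omega)=\iota(\partial\Bb_k)$.

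Finally, suppose $\iota$ maps two points of $\partial\Bb_k$ to the same point $x$. Then there is a complex geodesic $\gamma$ of $\Omega$ with $\gamma(r)\to x$ as $r\to\pm1$. Taking limits in~\eqref{eq:factor} gives
\begin{align*}
Q_x=-(1-\zeta)^2P_+=(1+\zeta)^2P_-,\qquad\Real P_\pm\geq0.
\end{align*}
Setting $\zeta=0$ shows that $\Real P_+(0)=0$, so $P_+$ is an imaginary constant. By~\eqref{eq:ReQ}, the point $x$ lies in the real tangent hyperplane at almost every boundary value of $\gamma$. Since $\partial\Omega$ is $C^1$, these hyperplanes all coincide. So $\Imag\ell_x\circ\gamma$ vanishes on $\Tb$, and hence on $\Db$. This is impossible.
\end{proof}

\section{Estimates on domains with $C^2$ boundary}\label{sec:est}

In this section and the next, $\partial\Omega$ is $C^2$. Then~\eqref{eq:ell} and the interior ball condition give the standard estimate
\begin{equation}\label{eq:Kdelta}
\abs{K_\Omega(0,z)+\tfrac12\log\delta(z)}\leq C.
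\end{equation}

\subsection{Second order estimates}

Let $\varphi_z=\Imag\ell_z-\delta=\mu-\Real a_z$. This is a non-negative convex function, and its differential at $w$ is $\Real(a_w-a_z)$. For a face $\Fc$, let $E_{\Fc}$ be the real span of $\Fc-\Fc$.

\begin{lemma}\label{lem:C2}
Let $\mu(z),\mu(w)\geq1/2$.
\begin{enumerate}
\item $\norm{a_w-a_z}\leq C\varphi_z(w)^{1/2}$. As $z,w\to\Fc$ and $v\to v_0\in E_{\Fc}$, we have $\abs{\Real(a_w-a_z)(v)}\leq o(1)\,\varphi_z(w)^{1/2}$.
\item If $z\in\Omega$ and $a_z(v)=0$, then $k_\Omega(z;v)\leq C\norm v\delta(z)^{-1/2}$. If in addition $z\to\Fc$ and $v\to v_0$ with $\Cb v_0\subset E_{\Fc}$, then $k_\Omega(z;v)=o(\delta(z)^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hessian of $\mu$ is bounded away from the origin. At points of $\Fc$ it vanishes on $E_{\Fc}$, since $\mu$ is constant on the convex set $\Fc$. If $\eta$ bounds the Hessian in the direction $v$ near $w$, then for small $t$
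\begin{align*}
0\leq\varphi_z(w+tv)\leq\varphi_z(w)+t\Real(a_w-a_z)(v)+\eta t^2.
\end{align*}
Taking $t=\pm(\varphi_z(w)/\eta)^{1/2}$ proves (1) when $\varphi_z(w)$ is small, and otherwise (1) is trivial. Part (2) follows in the same way from $\delta(z+\lambda v)\geq\delta(z)-\eta\abs\lambda^2$ for small $\lambda\in\Cb$.
\end{proof}

\subsection{The distance to the boundary along a geodesic}

\begin{proposition}\label{prop:depth}\
\begin{enumerate}
\item Every centered geodesic satisfies $\delta(\gamma(\zeta))\leq Cb(1-\abs\zeta)$, where $C$ depends only on $\Omega$.
\item For every $M>0$, if $\gamma$ is centered and $\delta(\gamma(0))$ is small enough, then
\begin{align*}
\int_{\Tb}\delta(\gamma(r\xi))\geq\tfrac15b(1-r)\qquad\text{whenever }0<1-r\leq Mb.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{Claim 1:} $\abs{\log f}\leq C$ on $\Db$. In particular, $p\geq c$.

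Let $x=\gamma(\xi)$ and $y=\gamma(\xi')$ be boundary values with $\abs{\xi-\xi'}<r$, where $r$ is small. Put $L=L_{(1-r)\xi}$ and $\eta=r^{1-\theta}$. We have $\abs{L(x)},\abs{L(y)}\leq C\eta$ and $\abs{L(0)}\geq1/2$. So $x$ and $y$ are within $C\eta$ of the hyperplane $\{L=0\}$. Points of $\Omega$ on this hyperplane satisfy $\abs\pi=1-r$, so $\delta\leq Cr$ on it by~\eqref{eq:Kdelta}. Thus for small $\lambda\in\Cb$,
\begin{align*}
\Imag(\lambda\ell_x(y))-C\abs\lambda^2\leq\delta(x+\lambda(y-x))\leq C\eta.
\end{align*}
Hence $\abs{a_x(y-x)}=\abs{\ell_x(y)}\leq C\eta^{1/2}$, and $\norm{a_x-a_y}\leq C\eta^{1/4}$ by Lemma~\ref{lem:C2}. So $\arg f=\arg a_\gamma(\gamma)$ is uniformly H\"older on $\Tb$. Its conjugate function is therefore uniformly bounded. Since $1\leq\abs{f(0)}\leq C$ and $p=\Real f$, the claim follows.

Differentiating $Q_w(\pi(w))=0$ gives $b\,d\pi_{\gamma(\zeta)}=\wt\gamma(\zeta)$. Since $\langle\gamma,\wt\gamma\rangle=\zeta f$, Claim 1 gives $\norm{\wt\gamma(\zeta)}\geq c\abs\zeta$. By the Schwarz lemma, $\norm{d\pi_{\gamma(\zeta)}}\leq C(1-\abs\zeta)/\delta(\gamma(\zeta))$. This proves (1) for $\abs\zeta\geq1/2$, and~\eqref{eq:ell} gives the rest.

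For (2), consider a sequence of centered geodesics with $z=\gamma(0)\to\Fc$; we suppress the index. By Lemma~\ref{lem:escape}, $\gamma\to\Fc$ uniformly and $b\to0$. The vectors $v=\gamma'(0)$ converge to some $v_0$ with $\Cb v_0\subset E_{\Fc}$. By (1), $\epsilon:=\delta(z)\leq Cb$.

\smallskip
\noindent\textbf{Claim 2:} $\int_{\Tb}\xi\,a_{\gamma(r\xi)}(v)=(1+o(1))b$, uniformly for $1-r\leq Mb$.

On $\Tb$ the function $\varphi_z\circ\gamma=\Imag\ell_z\circ\gamma$ has mean $\epsilon$. So in $L^2(\Tb)$,
\begin{align*}
\norm{\ell_z\circ\gamma}_2+\norm{a_\gamma-a_z}_2=O(\sqrt\epsilon)\quad\text{and}\quad\norm{a_\gamma(v)}_2=o(\sqrt\epsilon).
\end{align*}
Here we used Lemma~\ref{lem:C2}(1) and the Schwarz estimate $\abs{a_z(v)}\leq2\epsilon$. Thus $\arg f$ is within $O(\sqrt\epsilon)$ of a constant in $L^2$. So is $\log f$, and Claim 1 then gives $\norm{p-1}_2=O(\sqrt\epsilon)$. Therefore
\begin{align*}
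b=\int_{\Tb}\xi\,p\,a_\gamma(v)=\int_{\Tb}\xi\,a_\gamma(v)+o(b).
\end{align*}
By~\eqref{eq:b} and Claim 1, $\int_{\Tb}\varphi_{\gamma(\xi)}(\gamma(r\xi))\leq Cb(1-r)\leq CMb^2$. So Lemma~\ref{lem:C2}(1) gives $\int_{\Tb}\abs{a_{\gamma(r\xi)}(v)-a_{\gamma(\xi)}(v)}=o(b)$. This proves the claim.

Write $\gamma=\sum c_j\zeta^j$, and set $\alpha_j=\Real\int_{\Tb}(r\xi)^ja_{\gamma(r\xi)}(c_j)$ and $I(r)=\int_{\Tb}\delta(\gamma(r\xi))$. By convexity,
\begin{align*}
\mu(\gamma(re^{\pm it}\xi))-\mu(\gamma(r\xi))\geq\Real a_{\gamma(r\xi)}\big(\gamma(re^{\pm it}\xi)-\gamma(r\xi)\big).
\end{align*}
Integrating in $\xi$ and adding over both signs shows that $E(t):=\sum_{j\geq1}\alpha_j(1-\cos jt)\geq0$. Hence
\begin{align*}
-rI'(r)=\sum_{j\geq1}j\alpha_j=\int_0^{2\pi}\frac{E(t)}{1-\cos t}\frac{dt}{2\pi}\geq-\frac12\int_0^{2\pi}E(t)\cos t\,\frac{dt}{2\pi}=\frac{\alpha_1}4.
\end{align*}
By Claim 2, eventually $-I'(r)\geq b/5$ for $1-r\leq Mb$. Since $I(r)\to0$ as $r\to1$, part (2) follows.
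\end{proof}

\subsection{A contraction principle}

For $X\in\Xc$ let $\Dc_X$ be the space of leaves, and let $o\in\Dc_X$ be the leaf through $0$. Proposition~\ref{prop:rescale} identifies $\Dc_X$ with $D$ as a complex manifold. Define
\begin{align*}
\varrho(\Gamma,\Gamma')=\inf\{K_\Omega(y,y'):y\in\Gamma,\ y'\in\Gamma',\ h_X(y)=h_X(y')=1\}.
\end{align*}
This satisfies the triangle inequality, because the real flow is transitive on the points of height $1$ in each leaf. If $y\in\Gamma$ and $y'\in\Gamma'$ have height at most $H$, then applying $u_i$ shows that
\begin{equation}\label{eq:rho}
\varrho(\Gamma,\Gamma')\leq K_\Omega(y,y')+\log(1+H).
\end{equation}

The next result says that on a distant leaf, increasing the height brings one closer to $0$ at essentially the fastest possible rate.

\begin{proposition}\label{prop:climb}
There is a constant $C_0$ with the following property. For every $H\geq1$ there is $R$ such that, if $X\in\Xc$ and $\varrho(o,\Gamma)\geq R$, then some $y\in\Gamma$ satisfies
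\begin{align*}
h_X(y)\leq H\quad\text{and}\quad K_\Omega(0,y)\leq\varrho(o,\Gamma)-\tfrac12\log H+C_0.
\end{align*}
\end{proposition}

\begin{proof}
Parametrize $\Gamma$ by a centered geodesic $\gamma$. After a rotation,
\begin{align*}
h_X(\gamma(\zeta))=s_0(1-\abs\zeta^2)/\abs{1-\zeta}^2
\end{align*}
for some $s_0>0$. Proposition~\ref{prop:flow}(2) gives $K_\Omega(0,u_{is}\gamma(0))\leq\frac12\log(2s)$ for large $s$. So by~\eqref{eq:Kdelta}, $\delta(\gamma(r))\geq c(1-r)/s_0$ for $r$ near $1$. Proposition~\ref{prop:depth}(1) now gives $1/s_0\leq Cb$. At height $1$ we have $1-\abs\zeta\leq4/s_0$, so the same proposition gives
\begin{align*}
\varrho(o,\Gamma)\geq\tfrac12\log(s_0/b)-C.
\end{align*}

If $R$ is large, then $\delta(\gamma(0))$ is small by~\eqref{eq:rho} and Proposition~\ref{prop:flow}(1). So Proposition~\ref{prop:depth}(2) applies with $1-r=\kappa H/s_0$, for any fixed $\kappa\leq1$. Together with part (1), it gives $\xi\in\Tb$ such that $\abs{1-\xi}\geq c$ and $y=\gamma(r\xi)$ satisfies $\delta(y)\geq b(1-r)/10$. Then $h_X(y)\leq C\kappa H$. Fix $\kappa$, depending only on $\Omega$, with $C\kappa\leq1$. Finally, $K_\Omega(0,y)\leq\frac12\log(s_0/(bH))+C$ by~\eqref{eq:Kdelta}.
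\end{proof}

\begin{proposition}\label{prop:contraction}
Suppose $X_0,X_1,\dots\in\Xc$, $M>0$, and $m_n:\Dc_{X_n}\to\Dc_{X_{n-1}}$ are maps such that:
\begin{enumerate}
\item $\varrho(o,m_no)\leq M$;
\item for any leaves $\Gamma_1,\Gamma_2\in\Dc_{X_n}$ and points $y_l\in\Gamma_l$, there are points $y_l'\in m_n\Gamma_l$ with $K_\Omega(y_1',y_2')\leq K_\Omega(y_1,y_2)$ and $h_{X_{n-1}}(y_l')\leq\frac12h_{X_n}(y_l)+M$ for $l=1,2$.
\end{enumerate}
Then there are $j$ and $R$ such that every composition $m$ of $j$ consecutive maps satisfies
\begin{align*}
\varrho(o,m\Gamma)\leq\max\{\varrho(o,\Gamma)-1,R\}\quad\text{for all }\Gamma.
\end{align*}
\end{proposition}

\begin{proof}
Let $m$ be a composition of $j$ consecutive maps, and let $M'=\log(2+2M)$. Iterating (2) and using~\eqref{eq:rho}, we find that
\begin{equation}\label{eq:iterate}
\varrho(m\Gamma_1,m\Gamma_2)\leq K_\Omega(y_1,y_2)+M'
\end{equation}
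whenever the points $y_l\in\Gamma_l$ have height at most $2^j$. Let $d_j$ be the supremum of $\varrho(o,mo)$ over all such $m$. Then $d_j+M'$ is finite and subadditive, so $d_j/j$ converges to some $\tau\geq0$.

Combining~\eqref{eq:iterate} with Proposition~\ref{prop:climb} for $H=2^j$ gives a constant $R_j$ such that
\begin{align*}
\varrho(o,m\Gamma)\leq\max\{\varrho(o,\Gamma)+e_j,R_j\},\qquad e_j=d_j+M'+C_0-\tfrac j2\log2.
\end{align*}
In particular, $d_{n+j}\leq\max\{d_n+e_j,R_j\}$. If $\tau>0$, this forces $j\tau\leq e_j$ for every $j$. But $e_j/j\to\tau-\frac12\log2$. So $\tau=0$, and then $e_j\leq-1$ for large $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} in the $C^2$ case}\label{sec:C2}

Assume that $\partial\Omega$ is $C^2$ and $G$ is non-compact. By Section~\ref{sec:C1}, it suffices to show that $\Lc(\Omega)$ meets two faces. So suppose for a contradiction that $\Lc(\Omega)$ lies in a single face $\Fc$. Let $\ell=\ell_{\Fc}$, so that $\ell(gz)\to0$ as $g\to\infty$ for every $z\in\Omega$. Fix $\nu$ with $d\ell(\nu)=1$, and for $z$ near $\Fc$ let $\nu_z=\nu/d\ell_z(\nu)$.

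\subsection{There is only one flow}

\begin{lemma}\label{lem:bounded}
There is $X\in\Xc$ with $\inf_{g\in G}h_X(g0)>0$.
\end{lemma}

\begin{proof}
Suppose not. By Proposition~\ref{prop:flow}(1), $h_X(z)$ is continuous in $X$. Since $\Xc$ is compact, there is a finite set $\Sigma\subset G$ such that each $X\in\Xc$ has $h_X(g0)\leq1/2$ for some $g\in\Sigma$.

Starting from any $X_0\in\Xc$, choose $g_n\in\Sigma$ with $h_{X_{n-1}}(g_n0)\leq1/2$, and let $X_n=h_{X_{n-1}}(g_n0)\,g_n^*X_{n-1}$. Then $g_n$ maps leaves of $X_n$ to leaves of $X_{n-1}$, and $h_{X_{n-1}}\circ g_n\leq\frac12h_{X_n}$. So Proposition~\ref{prop:contraction} applies. It shows that the $X_0$-leaves $\Gamma_n$ through $y_n=g_1\cdots g_n0$ contain points $q_n$ of height $1$ in a fixed compact subset of $\Omega$.

On the other hand, $h_{X_0}(y_n)\leq2^{-n}$. So the curves $\{u^{X_0}_ty_n:t\in\Rb\}$, which lie in $G\cdot0$, leave every compact set. Hence $\ell\to0$ uniformly on them. The maximum principle on $\Gamma_n$ now gives $\ell(q_n)\to0$, a contradiction.
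\end{proof}

Fix such an $X$, and write $u_\zeta$ and $h$ for its flow and height. For $Y\in\Xc$ and real $t$ we have $K_\Omega(0,u^Y_t0)=K_{\Hb}(i,i+t)=\log\abs t+o(1)$ as $\abs t\to\infty$. Applying Proposition~\ref{prop:flow}(2) to $u^Y_{t+i}0$ and $u^Y_iy$ gives
\begin{equation}\label{eq:ultra}
K_\Omega(u^Y_t0,y)\leq\max\{K_\Omega(0,u^Y_t0),K_\Omega(0,y)\}+\log2\qquad\text{if }h_Y(y)=1.
\end{equation}

\begin{lemma}\label{lem:unique}
We have $\Xc=\{X\}$, and $h$ is $G$-invariant.
\end{lemma}

\begin{proof}
Let $Y\in\Xc$. By Proposition~\ref{prop:flow}(1) and (3), the holomorphic functions of $\zeta\in\overline{\Hb}$ considered below grow at most polynomially. So, by the Phragm\'en--Lindel\"of principle, those which are bounded on $\Rb$ are bounded on $\Hb$ and are given by their Poisson integrals.

\smallskip
\noindent\textbf{Claim 1:} $[X,Y]=0$.

The orbit $\Ad(G)X$ is bounded, by Lemma~\ref{lem:bounded} and Proposition~\ref{prop:flow}(4). So the entire function $e^{\zeta\ad Y}X\in\gL\oplus i\gL$ is bounded and $\gL$-valued on $\Rb$. On $\overline{\Hb}$ it equals $(u^Y_\zeta)^*X$, so it is bounded there. By reflection it is bounded on $\Cb$, and hence constant. This proves the claim.

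By Proposition~\ref{prop:flow}(1), it follows that each of the two flows does not decrease the height of the other, and preserves it for real times. Let $\omega_\zeta=u_\zeta\circ u^Y_{\zeta/10}$. For real $t$,
\begin{align*}
K_\Omega(0,\omega_t0)=K_\Omega(u_{-t}0,u^Y_{t/10}0)\quad\text{and}\quad K_\Omega(0,u_t0)=K_\Omega(u^Y_{t/10}0,\omega_t0).
\end{align*}
Applying~\eqref{eq:ultra} to both right sides gives $K_\Omega(0,\omega_t0)=\log\abs t+O(1)$. So $\delta(\omega_t0)$ is comparable to $t^{-2}$ for large $\abs t$.

\smallskip
\noindent\textbf{Claim 2:} The field $W=\lim_n(in+i)^{-2}\omega_{in}^*\nu$ exists and is non-zero.

By Proposition~\ref{prop:rescale}, the fields $(t+i)^{-2}\omega_t^*\nu$ approach the compact set $[c,C]\cdot\Xc$ as $t\to\pm\infty$. By the Poisson formula, $W$ exists and lies in the convex hull of this set. By Lemma~\ref{lem:cone}, the convex hull does not contain $0$.

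\smallskip
\noindent\textbf{Claim 3:} $W(z)\wedge V(z)=0$ in $\bigwedge^2_{\Cb}\Cb^d$, for all $z\in\Omega$ and $V\in\{X,Y\}$.

Fix $z$, and for a constant vector $v$ let
\begin{align*}
\Psi_v(\zeta)=(\zeta+i)^{-3}\,(\omega_\zeta^*\nu)(z)\wedge(\omega_\zeta^*v)(z).
\end{align*}
For large real $t$, put $y=\omega_tz$. Replacing $v$ by $v-d\ell_y(v)\nu_y\in\ker a_y$ does not change $\Psi_v(t)$. Also $k_\Omega(y;\nu)\leq Ct^2$. So Lemma~\ref{lem:C2}(2) shows that $\norm{\Psi_v}\leq C\norm v$ on $\Rb$, and that $\Psi_v(t)\to0$ as $t\to\pm\infty$ if $\Cb v\subset E_{\Fc}$. By the Poisson formula, $\Psi_{v_n}(in)\to0$ whenever $v_n\to v$ and $\Cb v\subset E_{\Fc}$.

The Poisson formula also gives $\ell(\omega_{in}z)\to0$. Let $v_n=nV(\omega_{in}z)$. This is the derivative at $0$ of the disc $\lambda\mapsto u^V_{n\lambda}\omega_{in}z$, which is defined for $\abs\lambda<1/10$. These discs converge to a disc in $\Fc$, so $v_n\to v$ with $\Cb v\subset E_{\Fc}$. Since $(\omega_{in}^*v_n)(z)=nV(z)$, the claim follows from $\Psi_{v_n}(in)\to0$.

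\smallskip
By Claims 2 and 3, $Y=\kappa X$ for a holomorphic function $\kappa$. By Claim 1, $\kappa$ is constant on leaves. Since $Y\in\Cc$, it is real and non-negative. So $\kappa$ is constant, and $\kappa=1$ because $h_Y(0)=h(0)$.

Finally, Proposition~\ref{prop:flow}(4) gives $h\circ g=h(g0)\,h$. So $g\mapsto h(g0)$ is a homomorphism to $\Rb_{>0}$. It is bounded away from zero, and hence trivial.
\end{proof}

\subsection{Sliding along the boundary}

Let $g_n\to\infty$ in $G$, and use the notation of Proposition~\ref{prop:rescale}. Given real numbers $\sigma_n\to\sigma$, define
\begin{align*}
A_n^{\sigma_n}(y)=A_n\big(y-\sigma_n\sqrt{\delta_n}\,\nu_n\big).
\end{align*}

\begin{lemma}\label{lem:chart}
There are functions $\alpha,\beta:D\to\Rb$, with $\beta$ bounded, such that $F_\sigma=F+\sigma\alpha+\sigma^2\beta$ is convex for every $\sigma\in\Rb$ and the following hold.
\begin{enumerate}
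\item $\delta\circ(A_n^{\sigma_n})^{-1}/\delta_n\to\Imag\zeta-F_\sigma(w)$ locally uniformly on $\Cb\times D$.
\item $A_n^{\sigma_n}\Omega$ converges in $\Xb_d$ to $\Omega_\sigma=\{(\zeta,w)\in\Cb\times D:\Imag\zeta>F_\sigma(w)\}$.
\item If $D=\Cb^{d-1}$, then $F_\sigma-F$ is affine.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi_n=\varphi_{z_n}$ and $x_n=z_n+B_nw$. The function in (1) equals
\begin{align*}
\Imag\zeta-\delta_n^{-1}\varphi_n\Big(x_n+\big(\sigma_n\sqrt{\delta_n}+(\zeta-i)\delta_n\big)\nu_n\Big).
\end{align*}
For $w\in D$ we have $x_n\to\Fc$ and $\varphi_n(x_n)/\delta_n\to F(w)$. By Lemma~\ref{lem:C2}(1), $\norm{d\varphi_n(x_n)}=O(\sqrt{\delta_n})$. So Taylor's theorem gives pointwise convergence in (1), with
\begin{align*}
\alpha(w)=\lim\delta_n^{-1/2}\,d\varphi_n(x_n)(\nu_n),\qquad\beta(w)=\tfrac12\,\mathrm{Hess}\,\mu(\lim x_n)(\nu,\nu).
\end{align*}
The functions are concave, so the convergence is locally uniform and $F_\sigma$ is convex.

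If $w\notin\overline D$, then $\varphi_n(x_n)/\delta_n\to\infty$, since otherwise $(iM,w)$ would lie in the closure of $\wh\Omega$ for large $M$. By Lemma~\ref{lem:C2}(1), the functions $\sqrt{\varphi_n}$ are uniformly Lipschitz on $\{\mu\geq1/2\}$. So for such $w$ the function in (1) tends to $-\infty$. Hence $A_n^{\sigma_n}\Omega\to\Omega_\sigma$. The same Lipschitz bound gives $\abs{\sqrt{F_\sigma}-\sqrt F}\leq C\abs\sigma$. So $\Omega_\sigma$, like $\wh\Omega$, contains no complex line. This proves (2).

If $D=\Cb^{d-1}$, then the affine map $w\mapsto\lim x_n\in\Fc$ is bounded, and hence constant. So $\beta$ is constant. Then $F+\sigma\alpha$ is convex for all $\sigma\in\Rb$, which forces $\alpha$ to be affine.
\end{proof}

For $z$ near $\Fc$ and small real $s$, the implicit function theorem gives a point
\begin{align*}
z[s]=z+(s+it)\nu_z,\qquad t\in\Rb,\quad t=O(s^2),
\end{align*}
which depends continuously on $s$ and satisfies $\delta(z[s])=\delta(z)$.

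\begin{lemma}\label{lem:slide}
Suppose $\sigma_n\to\sigma$, and either $\sigma=0$ or $D=\Cb^{d-1}$. Then for almost all $n$ (with respect to the ultrafilter),
\begin{align*}
K_\Omega\big(z_n[\sigma_n\sqrt{\delta_n}],\,G\cdot0\big)<1.
\end{align*}
\end{lemma}

\begin{proof}
Suppose not. After decreasing $\abs{\sigma_n}$, we may assume that $y_n=z_n[\sigma_n\sqrt{\delta_n}]$ is at distance exactly $1$ from $G\cdot0$. Write $y_n=g_n'q_n$ with $g_n'\in G$ and $K_\Omega(0,q_n)=1$. Then $q=\lim q_n$ does not lie in $G\cdot0$.

By Lemma~\ref{lem:chart}, $A_n^{\sigma_n}y_n\to\wh y=(i+iF_\sigma(0),0)$. So $A_n^{\sigma_n}g_n'$ converges to a biholomorphism $(\Omega,q)\to(\Omega_\sigma,\wh y)$. In both cases $F_\sigma-F$ is affine, so there is a complex affine isomorphism $(\Omega_\sigma,\wh y)\to(\wh\Omega,(i,0))$. Composing these maps with $\Phi^{-1}$ gives an automorphism of $\Omega$ sending $q$ to $0$, a contradiction.
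\end{proof}

The case $\sigma=0$ holds for every sequence $g_n\to\infty$. So there is $\epsilon_0>0$ such that
\begin{equation}\label{eq:step}
K_\Omega\big(z[\epsilon_0\sqrt{\delta(z)}],\,G\cdot0\big)<1\qquad\text{for all }z\in G\cdot0\text{ with }\delta(z)\leq\epsilon_0.
\end{equation}

\subsection{The orbit cannot slide far at constant depth}

From now on take $g_n=u_n$, so that $z_n=u_n0$. Call a sequence $y_n\in G\cdot0$ \emph{admissible}, with \emph{position} $\sigma$ and \emph{depth} $\lambda$, if for some $\sigma_n\to\sigma$ the points $A_n^{\sigma_n}y_n$ converge in $\Omega_\sigma$, and $\lambda=\lim\delta(y_n)/\delta_n$. Then $0<\lambda<\infty$.

\begin{lemma}\label{lem:position}
There is a constant $C$ such that every admissible sequence satisfies $\abs\sigma\leq C(\lambda+\lambda^{-1})$.
\end{lemma}

\begin{proof}
Let $q_n$ be the midpoint of a geodesic segment from $z_n$ to $y_n$. We have $h(y_n)=1$ by Lemma~\ref{lem:unique}. So~\eqref{eq:ultra} and~\eqref{eq:Kdelta} give
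\begin{equation}\label{eq:mid}
e^{2K_\Omega(z_n,q_n)}=e^{2K_\Omega(y_n,q_n)}\leq C\big(\delta_n\min\{1,\lambda\}\big)^{-1/2}.
\end{equation}
Let $\Lambda_n=(\ell_{z_n}-\ell_{y_n})/\sqrt{\delta_n}$. By~\eqref{eq:ell} and~\eqref{eq:mid}, $q_n\to\Fc$ and $\lim\abs{\Lambda_n(q_n)}\leq C(\lambda+\lambda^{-1})$. So it suffices to show that $\Lambda_n(q_n)\to\sigma$.

By admissibility, $\ell_{z_n}(y_n)=\sigma_n\sqrt{\delta_n}+O(\delta_n)$. In particular, $\varphi_{z_n}(y_n)=O(\delta_n)$. By Lemma~\ref{lem:C2}(1), $\Lambda_n$ converges to a complex affine function $\Lambda$, and $\Imag\Lambda$ is constant on $\Fc$.

Fix $R>0$. Let $q_n'$ be the point of the segment at distance $R$ from $q_n$ in the direction of $y_n$, or $y_n$ itself if that is closer. Apply~\eqref{eq:schwarz} to $\ell_{z_n}$ and $\ell_{y_n}$ at the pair $y_n,q_n'$. With~\eqref{eq:mid}, this gives
\begin{align*}
\abs{\lim\Lambda_n(q_n')-\sigma}\leq Me^{-2R},
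\end{align*}
where $M$ depends on the sequence but not on $R$.

Choose complex geodesics $\psi_n$ with $\psi_n(0)=q_n$ which pass through $q_n'$. They converge to a holomorphic disc in $\Fc$ containing $\lim q_n$ and $\lim q_n'$. On this disc $\Imag\Lambda$ is constant, and so $\Lambda$ is constant. Hence $\lim\Lambda_n(q_n)=\lim\Lambda_n(q_n')$. Now let $R\to\infty$.
\end{proof}

\subsection{The space of leaves is $\Cb^{d-1}$}

\begin{lemma}\label{lem:twodepths}
There are admissible sequences with depths $\lambda,\lambda'$ such that $\lambda'\leq\lambda/4$.
\end{lemma}

\begin{proof}
Suppose $y_n$ is admissible with position $\sigma$ and depth $\lambda$, and let $s_n=\epsilon_0\sqrt{\delta(y_n)}$. By Lemma~\ref{lem:C2}(1), $\nu_{y_n}=(1+O(\sqrt{\delta_n}))\nu_n$. So
\begin{align*}
y_n[s_n]=y_n+(s_n+O(\delta_n))\nu_n.
\end{align*}
Put $\sigma_n'=\sigma_n+s_n/\sqrt{\delta_n}$, which tends to $\sigma'=\sigma+\epsilon_0\sqrt\lambda$. Then $A_n^{\sigma_n'}y_n[s_n]$ converges in $\Cb\times D$. By Lemma~\ref{lem:chart}(1), $\Imag\zeta-F_{\sigma'}$ equals $\lambda$ at the limit point, which therefore lies in $\Omega_{\sigma'}$. By~\eqref{eq:step} and Theorem~\ref{thm:frankel}(2), there is an admissible sequence with position $\sigma'$.

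Start from $z_n$ and repeat this construction indefinitely. If the depths stayed in a compact subset of $(0,\infty)$, the positions would tend to infinity. This would contradict Lemma~\ref{lem:position}.
\end{proof}

\begin{lemma}\label{lem:entire}
$D=\Cb^{d-1}$.
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'$ be the positions of the two sequences in Lemma~\ref{lem:twodepths}. Write the first as $g_n'0$, and let $\Psi=\lim A_n^{\sigma_n}g_n':\Omega\to\Omega_\sigma$. Define $\Psi':\Omega\to\Omega_{\sigma'}$ in the same way. Since $\Xc=\{X\}$, Proposition~\ref{prop:rescale} and Lemma~\ref{lem:chart} give
\begin{align*}
\Psi_*X=\lambda\partial_\zeta\quad\text{and}\quad(\Imag\zeta-F_\sigma)\circ\Psi=\lambda h,
\end{align*}
and likewise for $\Psi'$. So both maps identify $\Dc_X$ biholomorphically with $D$. Let $m$ be the automorphism of $\Dc_X$ such that $\Psi(m\Gamma)$ and $\Psi'(\Gamma)$ lie over the same point of $D$. We check that the constant sequence $m_n=m$ satisfies hypothesis (2) of Proposition~\ref{prop:contraction}.

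Let $\gamma$ be a complex geodesic through two given points, and write $\Psi'\circ\gamma=(\phi',w)$. For $r<1$ and $s\in\Rb$, let $N_s$ be the harmonic function on $r\Db$ with boundary values $F_s\circ w$. At each point of $r\Db$, the difference $N_s-F_s\circ w$ is a non-negative polynomial in $s$ of degree at most two. Its $s^2$-coefficient is at most $2\sup\abs\beta$. Also $N_{\sigma'}\leq\Imag\phi'$. Therefore
\begin{align*}
N_\sigma-F_\sigma\circ w\leq2(N_{\sigma'}-F_{\sigma'}\circ w)+M_0\leq2\lambda'\,h\circ\gamma+M_0,
\end{align*}
where $M_0=4(\sigma-\sigma')^2\sup\abs\beta$. As $r\to1$, the functions $N_\sigma$ increase to a harmonic function $N\geq F_\sigma\circ w$ on $\Db$ satisfying the same bound. Choose a holomorphic function $\phi$ with $\Imag\phi=N+1$. Then $\wh\gamma=\Psi^{-1}(\phi,w)$ is a holomorphic disc in $\Omega$. The leaf through $\wh\gamma(\zeta)$ is the image under $m$ of the leaf through $\gamma(\zeta)$, and
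\begin{align*}
h\circ\wh\gamma\leq\tfrac12h\circ\gamma+(M_0+1)/\lambda.
\end{align*}
This verifies the hypothesis.

So there are $j$ and $R$ such that every leaf $\Gamma$ satisfies $\varrho(o,m^{jn}\Gamma)\leq R$ for large $n$. The Kobayashi pseudo-distance of $\Dc_X\cong D$ is invariant under $m$ and is at most $\varrho$. Hence it is bounded by $2R$. But a convex domain other than $\Cb^{d-1}$ has a supporting hyperplane, and so has unbounded Kobayashi pseudo-distance.
\end{proof}

We can now finish the proof. Let $\sigma\in\Rb$ be arbitrary. By Lemmas~\ref{lem:entire} and~\ref{lem:slide}, there are points $y_n\in G\cdot0$ within distance $1$ of $z_n[\sigma\sqrt{\delta_n}]$. They form an admissible sequence with position $\sigma$. By~\eqref{eq:ell}, its depth lies in $[e^{-2},e^2]$. For large $\sigma$ this contradicts Lemma~\ref{lem:position}. Hence $\Lc(\Omega)$ meets two faces, and Theorem~\ref{thm:main} is proved. \qed

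\section{Proof of Proposition~\ref{prop:example}}\label{sec:example}

Let $\chi\geq0$ be a non-zero smooth function on $\Cb^{d-1}$ with compact support. For small $\epsilon>0$, the function $F(w)=\norm w^2+\epsilon\chi(w)$ is convex. The Cayley transform $\zeta=i(1+z_1)/(1-z_1)$, $w=z'/(1-z_1)$ identifies $\{\Imag\zeta>F(w)\}$ with
\begin{align*}
\Omega=\{z=(z_1,z'):\norm z^2+\epsilon q(z)<1\},\qquad q(z)=\abs{1-z_1}^2\chi\Big(\frac{z'}{1-z_1}\Big),
\end{align*}
where $q=0$ when $z_1=1$. The function $q$ is smooth away from $e_1=(1,0)$ and homogeneous of degree two about $e_1$. So it is $C^{1,1}$. Hence for small $\epsilon$ the domain $\Omega$ is strictly convex with $C^{1,1}$ boundary, and $\partial\Omega\setminus\{e_1\}$ is smooth and strongly convex. Real translations in $\zeta$ show that $e_1\in\Lc(\Omega)$.

Suppose $\Lc(\Omega)$ contains another point. By the Wong--Rosay theorem~\cite{W,R}, there is a biholomorphism from $\{\Imag\zeta>F(w)\}$ to $\{\Imag\zeta>\norm w^2\}$. Since $F$ is convex, the leaves of $\partial_\zeta$ are complex geodesics. As in the proof of Lemma~\ref{lem:identify}, their images have a common endpoint, and after composing with an automorphism we may assume that the map preserves $\partial_\zeta$. It then has the form $(\zeta+\phi(w),\psi(w))$ with $\phi$ and $\psi$ entire. So $F=\norm\psi^2-\Imag\phi$ is real analytic. This is impossible, because $\chi$ is non-zero and has compact support. Thus $\Lc(\Omega)=\{e_1\}$. \qed

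\end{document}
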